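\documentclass[12pt, leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{eucal}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Pm}{\mathscr{P}^{-}}
\newcommand{\Pp}{\mathscr{P}^{+}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator*{\osc}{osc}

\title{Free boundary regularity for nonvariational \\ singular elliptic equations in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the structure of the free boundary of the minimal solution to $F(D^2u)=\gamma u^{\gamma-1}\chi_{\{u>0\}}$, $0<\gamma<1$, in a planar domain. The operator $F$ is only assumed to be uniformly elliptic, and no flatness is required of the solution. The free boundary is a finite union of disjoint $C^{1,\mu}$ Jordan curves and isolated points, with universal bounds on its length and on the distance between components of the zero set. Isolated points occur for some convex, rotation invariant operators. They do not occur under an explicit bound on the ellipticity ratio, nor for generic boundary data. The proof uses no monotonicity formula. It rests on a sharp gradient estimate for entire solutions and on the convexity of blow-ups of the zero set.
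\end{abstract}

\section{Introduction}

This paper describes the free boundary of the singular absorption problem
\begin{equation}\label{problem}
\left\{
\begin{array}{rllll}
F(D^2u)&=&\gamma u^{\gamma-1}&\text{in}&\{u>0\},\\
u=|\nabla u|&=&0&\text{on}&\mathfrak F:=\partial\{u>0\}\cap\Omega,\\
u&=&f&\text{on}&\partial\Omega,
\end{array}
\right.
\end{equation}
when $\Omega$ is a planar domain. Here $0<\gamma<1$, the datum $f$ is positive, and $F$ is any uniformly elliptic operator. Such problems model a reactant diffusing in a porous catalyst, and $K=\{u=0\}$ is the region that the reactant fails to reach. The absorption term decreases with $u$, so solutions are not unique. We study the minimal solution constructed by Ara\'ujo and Teixeira \cite{AT}, which is the infimum of all positive supersolutions.

When $F$ is the Laplacian, \eqref{problem} is the Euler--Lagrange equation of $\int\frac12|\nabla u|^2+u^\gamma$. Phillips \cite{P1,P2} obtained the optimal growth and the Hausdorff estimates for minimizers, and Alt and Phillips \cite{AP} proved that their free boundaries are regular in the plane. Flat free boundaries are treated by viscosity methods in \cite{DSS2}. For singular points in higher dimensions see \cite{W,SY,FR}. In all this work the classification of blow-ups relies on the energy, which forces them to be homogeneous.

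For fully nonlinear operators, \cite{AT} establishes the optimal growth and nondegeneracy of minimal solutions, and gives Hausdorff estimates when $F$ is asymptotically concave. Wu and Yu \cite{WY} proved that the regular part of the free boundary is $C^1$ when $F$ is convex and $1<\gamma<2$, a range in which the comparison principle holds. Zahl \cite{Z} recently showed that \emph{flat} free boundaries are smooth for $\gamma>2/3$ and smooth, possibly nonconvex, operators with controlled behavior at infinity. These results do not say which free boundary points of \eqref{problem} are flat. Perron solutions are delicate even for the Laplacian. In the limit case $\gamma=0$ their planar blow-ups were classified only recently, by Abedin, Feldman and Stinson \cite{AFS}, who recover a variational structure for them. No such structure is available for a general $F$.

Our main result, Theorem \ref{main}, settles the two-dimensional case. The set $K$ has finitely many components, and each of them is either a point or the closure of a $C^{1,\mu}$ domain. Thus
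\[
\mathfrak F=\{\text{finitely many disjoint $C^{1,\mu}$ Jordan curves}\}\cup\{\text{finitely many points}\}.
\]
Moreover, if $\rho_0=\dist(K,\partial\Omega)$, distinct components of $K$ are at distance at least $c\rho_0$, and
\[
\mathcal H^1(\mathfrak F\cap B_r(X))\le Cr\qquad\text{for }r\le c\rho_0 .
\]
The constants $c$, $C$ and $\mu$ depend only on $\gamma$ and on the ellipticity constants $\lambda,\Lambda$. The operator need not be convex, concave, differentiable or homogeneous, and it need not have a limit at infinity.

The isolated points cannot be removed from this statement. In Section \ref{S:iso} we exhibit, for every $\gamma$, a convex and rotation invariant operator whose minimal solution is a multiple of $|X|^{2/(2-\gamma)}$. This has no counterpart for planar minimizers of the energy. We also show that there are no isolated points if
\begin{equation}\label{ratio}
\frac\Lambda\lambda<1+\frac{2\sqrt{2\gamma(1-\gamma)}}{2-\gamma},
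\end{equation}
and that, for any $F$, there are none for the data $f+t$, except for finitely many $t\ge0$.

The method is to compare $u$, at each point, with the one-dimensional solution tangent to it. Comparisons of this kind appear in De Silva and Savin \cite{DSS1} and, in surface theory, in G\'alvez and Mira \cite{GM}. The tangent solution is labeled by a direction $\vartheta$ and an energy $P$, and the map $(\vartheta,P)$ is quasiregular away from critical points. In Section \ref{S:osc} this yields an oscillation estimate for $\vartheta$ up to a free boundary of unknown regularity. In Section \ref{S:grad} it yields $P\le0$ for entire solutions. This is an inequality of Modica type \cite{M,CGS}; see \cite{G} for some fully nonlinear versions. Our proof is topological, and does not use the maximum principle for $P$ on which those works rest. Section \ref{S:convex} combines the inequality with minimality to show that blow-ups of $K$ are convex, and Section \ref{S:reg} proves the main theorem. The arguments are two-dimensional, and we make no claim about higher dimensions.

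\section{Mathematical set-up}\label{S:setup}

Let $\Omega\subset\R^2$ be a bounded $C^2$ domain and let $f$ be continuous and positive on $\partial\Omega$. We assume that $F(0)=0$ and
\[
\Pm(M-N)\le F(M)-F(N)\le\Pp(M-N),
\]
where $\mathscr P^\pm$ are the Pucci operators with constants $0<\lambda\le\Lambda$. Set
\[
\beta(t)=\gamma t^{\gamma-1},\qquad\alpha=\frac2{2-\gamma},\qquad s=\alpha\gamma=2\alpha-2 .
\]

We recall the construction in \cite{AT}. Let $\beta_\eps(t)=\beta(t)B(\eps^{-\alpha}t)$, where $B$ is smooth and nondecreasing, $B=0$ on $(-\infty,\sigma_0]$ for some $\sigma_0>0$, and $B=1$ on $[1+\sigma_0,\infty)$. By Perron's method \cite[Theorem 3.2]{AT}, \cite{RT}, the problem
\begin{equation}\label{Ee}\tag{$E_\eps$}
F(D^2u_\eps)=\beta_\eps(u_\eps)\ \text{ in }\Omega,\qquad u_\eps=f\ \text{ on }\partial\Omega
\end{equation}
has a solution lying below every continuous supersolution that is at least $f$ on $\partial\Omega$. For small $\eps$ we have $u_\eps\ge\sigma_0\eps^\alpha$, and $u_\eps$ decreases as $\eps\downarrow0$. The \emph{minimal solution} of \eqref{problem} is $u=\lim u_\eps$. Call $w$ a \emph{positive supersolution} in $D$ if $w$ is continuous and positive on $\overline D$ and $F(D^2w)\le\beta(w)$ in $D$ in the viscosity sense. Each $u_\eps$ is a positive supersolution, and each positive supersolution is a supersolution of \eqref{Ee} for small $\eps$. Hence
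\begin{equation}\label{inf}
u=\inf\{w: w\text{ is a positive supersolution in }\Omega,\ w\ge f\text{ on }\partial\Omega\}.
\end{equation}

Several of our results do not use minimality. For these we fix $L\ge1$ and adopt the following definition.

\begin{definition}\label{def}
A \emph{solution} in an open set is a function $u\ge0$ such that $v:=u^{1/\alpha}$ is locally Lipschitz with $|\nabla v|\le L$, and $F(D^2u)=\beta(u)$ in $G:=\{u>0\}$.
\end{definition}

This class is preserved by rigid motions and by the rescalings $r^{-\alpha}u(X_0+rX)$. These change $F$, but not its ellipticity constants. In the plane, Nirenberg's theorem \cite{N} and Caffarelli's Schauder theory \cite[Theorem 8.1]{CC} give interior H\"older estimates on second derivatives for every uniformly elliptic $F$. Thus $|D^2u|\le Cv^{\alpha-2}$ away from the fixed boundary. Likewise, solutions $u_k$ in $B_{R_k}$, with $R_k\to\infty$ and $u_k(0)$ bounded, subconverge together with their operators to an entire solution. The convergence is locally uniform, and it is locally $C^2$ where the limit is positive. We pass to such subsequences without comment.

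Solutions are nondegenerate: if $X\in G$ then $S:=\sup_{B_r(X)}u\ge cr^\alpha$. Indeed, $u(Y)-\beta(S)|Y-X|^2/(5\Lambda)$ has no positive interior maximum. Consequently every disc of radius $r\ge C\delta$ contains a disc of radius $cr$ that misses $\{0<v<\delta\}$. Iterating over subsquares, we find $0<\sigma<\min\{s,1\}$ such that every solution in $B_{2r}$ satisfies
\begin{equation}\label{layer}
|B_r\cap\{0<v<\delta r\}|\le C\delta^{2\sigma}r^2 .
\end{equation}

For a unit vector $\nu$, define $h$ and $W$ by
\[
F\big(h(t,\nu)\,\nu\otimes\nu\big)=\beta(t),\qquad W(t,\nu)=\int_0^th(\tau,\nu)\,d\tau .
\]
Ellipticity gives
\begin{equation}\label{W}
t^\gamma/\Lambda\le W(t,\nu)\le t^\gamma/\lambda,\qquad|W(t,\nu)-W(t,\nu')|\le Ct^\gamma|\nu-\nu'| .
\end{equation}
Let $U_\nu$ be the solution of $U'=\sqrt{2W(U,\nu)}$, $U(0)=0$, that is positive on $(0,\infty)$. It is comparable to $t^\alpha$. We call $U_\nu((X\cdot\nu-b)_+)$ a \emph{half-plane solution}. For $m>0$ let $U_{\nu,m}$ be the even solution of $U''=h(U,\nu)$ with $U(0)=m$. Then $U_{\nu,m}(X\cdot\nu)$ is a positive solution of the equation, and $U_{\nu,m}(t)\to U_\nu(|t|)$ locally uniformly as $m\to0$.

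The following conventions are used throughout.
\begin{itemize}
\item Points are written $X=(X_1,X_2)$, and $d(X)=\dist(X,\partial\Omega)$.
\item For any solution, $v=u^{1/\alpha}$, $G=\{u>0\}$ and $K=\{u=0\}$.
\item We abbreviate $U=U_{e_2}$ and $U_m=U_{e_2,m}$.
\item Constants are \emph{universal} if they depend only on $\gamma,\lambda,\Lambda$ and $L$. For minimal solutions, Proposition \ref{basic} provides an $L$ that depends only on $\gamma,\lambda,\Lambda$.
\end{itemize}

\section{Comparison properties of minimal solutions}\label{S:min}

This section collects what we need from minimality. We start with a version of Serrin's planar barrier argument \cite{S} that allows for the absorption term.

\begin{lemma}\label{arc}
There are $\eta,c>0$, depending only on $\gamma,\lambda,\Lambda$, with the following property. If $w>0$ is continuous in $B_{12}$, $\Pm(D^2w)\le\eta w^{\gamma-1}$, and $w\ge1$ on an arc joining $\overline{B_1}$ to $\partial B_5$, then $w\ge c$ in $B_1$.
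\end{lemma}

\begin{proof}
Let $D\Subset B_{12}$ be open, let $p$ be smooth with $\nabla p\ne0$ on $\overline D$, and suppose that $w\ge m>0$ on $\partial D\cap\{p>0\}$. For $k$ large and then $a$ small, the functions $b_t=a(e^{k(p-t)}-1)_+^\alpha$, $t\ge0$, are smaller than $m$. They satisfy $\Pm(D^2b_t)\ge ca^{2-\gamma}b_t^{\gamma-1}$ where positive. If $\eta$ is small, no contact with $w$ occurs as $t$ decreases from $\max p$ to $0$. Hence $w\ge b_0$ in $D$.

After a rotation, the arc first leaves the square $(-3,3)^2$ through its top side. So a subarc $\Gamma$ crosses the strip $1\le X_2\le3$ within $|X_1|\le3$. Take $p=X_1+5-9(X_2-2)^2$, and let $D$ be the component of $\{p>0\}\setminus\Gamma$ containing $Y=(-4,2)$. Then $D\subset\{X_1\le3\}$, and we obtain $w\ge c$ in $B_{1/10}(Y)$. A second application, with $p=6-|X-Y|$ and $D=B_6(Y)\setminus\overline{B_{1/10}(Y)}$, concludes the proof.
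\end{proof}

The growth estimate in the next statement is due to \cite{AT}. We include a short planar proof in order to track the constants.

\begin{proposition}\label{basic}
We have $|\nabla u_\eps^{1/\alpha}|\le C(1+u_\eps^{1/\alpha}/d)$, and $u_\eps\to u$ uniformly in $\overline\Omega$. The set $K$ is compact in $\Omega$, and $u$ is a solution in the $c\rho_0$-neighborhood of $K$, where $\rho_0=\dist(K,\partial\Omega)$. The constants $c$, $C$ and $L$ depend only on $\gamma,\lambda,\Lambda$. Finally, if $w$ is a positive supersolution in an open set $D\Subset\Omega$, then
\begin{equation}\label{CP}
w>u\ \text{ on }\partial D\quad\Longrightarrow\quad w\ge u\ \text{ in }D .
\end{equation}
\end{proposition}

\begin{proof}
Let $B_{12r}(X)\subset\Omega$ and $S=\sup_{B_r(X)}u_\eps$. Since $F(D^2u_\eps)\ge0$, the maximum principle gives an arc from $B_r(X)$ to $\partial B_{5r}(X)$ on which $u_\eps>S/2$. By Lemma \ref{arc}, either $S\le Cr^\alpha$ or $u_\eps\ge cS$ in $B_r(X)$. Thus
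\[
\sup_{B_r(X)}u_\eps\le C\Big(r^\alpha+\inf_{B_r(X)}u_\eps\Big).
\]
The gradient bound follows from interior estimates, with $r=c\min\{u_\eps^{1/\alpha}(X),d(X)\}$.

Let $\delta$ be small and $A\delta^\alpha=\frac12\min f$. The functions $A(t-d)_+^\alpha$, $0\le t\le\delta$, are strict subsolutions where positive. Sliding in $t$ shows that they lie below $u_\eps$. So the $u_\eps$ are uniformly positive near $\partial\Omega$, and standard boundary estimates give equicontinuity there. The assertions about $u$ follow. For \eqref{CP} take $\eps$ small. The function equal to $\min\{w,u_\eps\}$ in $D$ and to $u_\eps$ elsewhere is then a supersolution of \eqref{Ee}, so $w\ge u_\eps$ in $D$.
\end{proof}

We need to compare $u$ with $U(|X_2|)$. This function is not positive, so \eqref{CP} does not apply directly.

\begin{proposition}\label{minimal}
Let $u$ be a minimal solution with $K\ne\emptyset$. In any system of Euclidean coordinates the following hold.
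\begin{enumerate}
\item[(a)] If $D\Subset\Omega$ is open and $u\le U(|X_2|)$ on $\partial D$, then $u\le U(|X_2|)$ in $D$.
\item[(b)] In every disc $B\Subset G$ there is $\psi>0$ with $\Pm(D^2\psi)\le\frac12\beta'(u)\psi$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (b) take $\psi=u_\eps-u\ge0$. In $G$ we have
\begin{equation}\label{psi}
\Pm(D^2\psi)\le\beta(u_\eps)-\beta(u)\le0 .
\end{equation}
Since $\psi>0$ on $K$, the strong maximum principle gives $\psi>0$ in $G$. Now take $\eps$ small.

For (a) we first approximate $u$ from below. Fix a small $\delta$ such that $D\Subset\Omega':=\{d>2\delta\}$, and such that $d$ is $C^2$ and $u>0$ in $\{d\le3\delta\}$. For small $\tau>0$ let $z_\tau$ be the minimal solution in $\Omega'$ with datum $u-\tau$. Translates of $u_\eps$ compete in \eqref{inf}, so there is $r(\tau)>0$ with
\begin{equation}\label{transl}
z_\tau\le u(\cdot+Y)\qquad\text{for }|Y|\le r(\tau).
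\end{equation}
As $\tau\downarrow0$, the functions $z_\tau$ increase, locally uniformly, to some $z\le u$ that solves the equation in $\{z>0\}$. We claim that $z=u$.

Suppose not. Then, by the strong maximum principle, $z<u$ throughout $G_1\cap\Omega'$ for some component $G_1$ of $G$. This component reaches $\partial\Omega$, because $u$ is a subsolution of $F=0$. Set $b=u+k(2\delta^2-d^2)$ on $\{\delta\le d\le3\delta\}$. For $\delta$ and $k>0$ small,
\[
F(D^2b)\le\beta(u)+k(-2\lambda+C\delta)\le\beta(b),
\]
where $C$ depends on $\Omega$ and on a lower bound for $u$ near $\partial\Omega$. Take $k$ so small that $z<b$ on $G_1\cap\{d=3\delta\}$, and let $\tau=k\delta^2$. Let $w$ solve \eqref{Ee} minimally in $\Omega'$ with datum $u-\tau$. For small $\eps$ we have $w<b$ on $G_1\cap\{d=3\delta\}$, and $w>b$ on $\{d=2\delta\}$. Consider the function equal to
\[
w\ \text{ if }d\ge3\delta,\qquad\min\{w,b\}\ \text{ if }2\delta\le d\le3\delta,\qquad b\ \text{ if }\delta\le d\le2\delta .
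\]
It is a positive supersolution in $G_1\cap\{d>\delta\}$. It exceeds $u$ on the boundary of this set, where either $u=0$ or $d=\delta$. Yet it is smaller than $u$ on $\{d=2\delta\}$. This contradicts \eqref{CP} and proves the claim.

Now let $\pi_r(X)=(X_1,\operatorname{sgn}(X_2)(|X_2|-r)_+)$ and $D_r=\pi_r^{-1}(D)$, with $r\le r(\tau)$ small. By \eqref{transl}, on $\partial D_r$ we have
\[
z_\tau\le u\circ\pi_r\le U((|X_2|-r)_+)<U_m(X_2)
\]
for all small $m$. By \eqref{CP} applied to $z_\tau$, we get $z_\tau\le U_m(X_2)$ in $D_r$. Let $m$, $r$ and $\tau$ tend to zero, in this order.
\end{proof}

\section{Oscillation of the direction of the gradient}\label{S:osc}

In this section and the next, $u$ is an arbitrary solution. Where $\nabla u\ne0$, put
\[
\nu=\frac{\nabla u}{|\nabla u|}=(\cos\vartheta,\sin\vartheta),\qquad P=\frac12|\nabla u|^2-W(u,\nu).
\]
The angle $\vartheta$ may be multivalued, but $d\vartheta$ is a closed form. We always have $|P|\le Cv^s$. By \eqref{W}, $P<0$ near the critical points of $u$ in $G$, and we regard these points as belonging to $\{P<0\}$. On $\{P\ge0\}$ we have $|\nabla v|\ge\kappa_0:=\alpha^{-1}\sqrt{2/\Lambda}$.

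The matrix $M=D^2u-h(u,\nu)\,\nu\otimes\nu$ is the difference of two matrices on which $F$ takes the same value. Hence $\Pm(M)\le0\le\Pp(M)$, and in two dimensions this gives $-\det M\ge c|M|^2$. Differentiating, we find almost everywhere
\[
\nabla\vartheta=\frac{M\nu^\perp}{|\nabla u|},\qquad\nabla P=|\nabla u|\,M\nu-q\nabla\vartheta,\qquad|q|\le Cv^s .
\]
The term with $q$ comes from the Lipschitz dependence of $W$ on $\nu$. It drops out of the Jacobian, so $d\vartheta\wedge dP=J\,dX$ with $J=-\det M$. Therefore, wherever $|\nabla v|\ge\kappa>0$,
\begin{equation}\label{QR}
|\nabla P|\le Cv^s|\nabla\vartheta|,\qquad J\ge cv^s|\nabla\vartheta|^2,\qquad|\nabla\vartheta|\le C/v,
\end{equation}
with constants that also depend on $\kappa$.

Let $B$ be a disc on which $|\nabla v|\ge\kappa$ and $v$ is comparable to $r$. By \eqref{QR}, the map $(\vartheta,r^{-s}P)$ is quasiregular in $B$. We use the following classical facts; see \cite[Chapters 5 and 16]{AIM}. The map is either constant, or open and discrete with positive local degree. Each component solves a uniformly elliptic equation in divergence form, and so obeys the maximum principle and the Harnack and Caccioppoli inequalities. In particular, for $\xi=(\vartheta-a)_+$,
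\begin{equation}\label{local}
\osc_{\frac12B}\xi\le C\|\nabla\xi\|_{L^2(B)},\qquad\osc_{\frac12B}\vartheta\le Cr^{-s}\osc_BP .
\end{equation}
The first inequality is the Courant--Lebesgue lemma. The second follows from the first, from \eqref{QR}, and from the Caccioppoli inequality for $P$.

Since $P$ vanishes on the free boundary, its conjugate $\vartheta$ satisfies a weak Neumann condition there. The next theorem exploits this without any assumption on the free boundary.

\begin{theorem}[Oscillation decay]\label{osc}
Let $u$ be a solution in $B_R$ with $u(0)>0$, and let $E_r$ be the component of $G\cap B_r$ containing $0$. Suppose that $|\nabla v|\ge\kappa$ in $E_R$ and that $\vartheta$ has a continuous determination there. Then
\[
\osc_{E_r}\vartheta\le C(r/R)^\mu\qquad\text{for }v(0)\le r\le R/6,
\]
where $C$ and $\mu>0$ depend only on $\kappa$ and universal constants.
\end{theorem}

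\begin{proof}
By scaling and iteration, it suffices to take $R=6$ and $v(0)\le1$ and to prove
\begin{equation}\label{two}
\osc_{E_1}\vartheta\le C,\qquad\osc_{E_1}\vartheta\le(1-c)\osc_{E_6}\vartheta .
\end{equation}
We call the integral curves of $\nabla v/|\nabla v|^2$ \emph{ascending curves}. Along them $v$ increases at unit rate, and their speed is at most $1/\kappa$.

First we claim that, for $\xi=(\vartheta-a)_+$ and $\zeta\in C_c^1(B_3)$,
\begin{equation}\label{cacc}
\int_{E_3}\zeta^2v^s|\nabla\xi|^2\le C\int_{E_3}|\nabla\zeta|^2v^s\xi^2 .
\end{equation}
Indeed, $P_\eta=\operatorname{sgn}(P)(|P|-\eta)_+$ vanishes near $K$, so $\int_{E_3}d(\zeta^2\xi)\wedge dP_\eta=0$. By \eqref{QR} and the Cauchy--Schwarz inequality, \eqref{cacc} holds with the left side restricted to $\{|P|>\eta\}$. Let $\eta\to0$, and note that $\nabla\vartheta=0$ almost everywhere on $\{P=0\}$.

Fix a small $\delta$, and set
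\[
\Sigma=E_3\cap\{v\ge\delta\},\qquad a_0=\sup_\Sigma\vartheta,\qquad N=\min\Big\{1,\ \sup_{E_3}\vartheta-a_0\Big\}.
\]
We next prove that
\begin{equation}\label{narrow}
\sup_{E_1}\vartheta\le a_0+N/2 .
\end{equation}
Let $\delta_j=2^{-j}\delta$, $\ell_j=\delta_j^{\sigma/2}$, $r_0=2$ and $r_{j+1}=r_j-3\ell_j$. For small $\delta$ we have $r_j>1$ and $\delta_j/\kappa\le\ell_j/2$. Suppose that $\vartheta\le a_j$ on $E_3\cap B_{r_j}\cap\{v\ge\delta_j\}$, with $a_j\ge a_0$, and put $\xi=(\vartheta-a_j)_+$. Integrating $|\nabla\vartheta|\le C/v$ along ascending curves gives $\xi\le C\log_+(\delta_j/v)$ in $E_3\cap B_{r_j-\ell_j}$. Also $\xi\le N$ if $N<1$. In either case $v^s\xi^2\le C\delta_j^sN^2$ there. By \eqref{cacc} and \eqref{layer},
\[
\int_{E_3\cap B_{r_j-2\ell_j}}v^s|\nabla\xi|^2\le C\ell_j^{-2}\delta_j^{s+2\sigma}N^2=C\delta_j^s\ell_j^2N^2 .
\]
Let $X\in E_3\cap B_{r_{j+1}}$ with $\delta_{j+1}\le v(X)<\delta_j$. The ascending curve from $X$ to the level $\delta_j$ is covered by a bounded number of discs of radius $c\delta_j$. Applying \eqref{local} on each of them gives $\xi(X)\le C\ell_jN$. So we may take $a_{j+1}=a_j+C\ell_jN$. For small $\delta$ we have $C\sum\ell_j\le1/2$, and \eqref{narrow} follows. The same argument applies to $-\vartheta$.

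Finally, any two points of $\Sigma$ can be joined in $E_4\cap\{v\ge\delta\}$: join them in $E_3$, and push the path along ascending curves up to the level $\delta$. They are therefore joined by a chain of at most $C(\delta)$ discs of radius $c\delta$. Thus $\osc_\Sigma\vartheta\le C$, and \eqref{narrow} gives the first inequality in \eqref{two}. For the second, suppose that $0\le\vartheta\le\omega$ in $E_6$. By the Harnack inequality along these chains, after replacing $\vartheta$ with $\omega-\vartheta$ if necessary, $a_0\le(1-c)\omega$. Then \eqref{narrow} gives $\sup_{E_1}\vartheta\le(1-c/2)\omega$.
\end{proof}

\section{Sharp gradient estimate}\label{S:grad}

We now show that no entire solution is steeper than the half-plane solution with the same height and direction. The set $\{p:|p|^2\le2W(t,p/|p|)\}$ need not be convex, and the proof is global. If $P$ were positive somewhere, the gradient would turn clockwise at large scales, and this is impossible.

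\begin{theorem}[Sharp gradient estimate]\label{modica}
Every solution in $\R^2$ satisfies $P\le0$, that is,
\[
\frac12|\nabla u|^2\le W\Big(u,\frac{\nabla u}{|\nabla u|}\Big).
\]
If $P=0$ at a point of $G$, then the component of $G$ containing that point is a half-plane, on which $u$ is a half-plane solution.
\end{theorem}

\begin{proof}
\emph{Step 1: a finite measure.} Let $\chi$ be Lipschitz and vanish on $(-\infty,p]$ for some $p>0$. For $\zeta\in C_c^1(\R^2)$, the function $\zeta\chi(P)$ has compact support in $\{P>0\}$. Since $d\vartheta$ is closed,
\begin{equation}\label{ident}
\int\zeta\chi'(P)J=\int\chi(P)\,d\zeta\wedge d\vartheta .
\end{equation}
Use this with $\zeta^2$ in place of $\zeta$ and with $\chi(t)=(t_+^{\sigma/s}-\eta)_+$. Where $\chi(P)>0$ we have $\chi'(P)\ge cv^{\sigma-s}$ and $\chi(P)\le Cv^\sigma$. Applying \eqref{QR} and letting $\eta\to0$, we get
\[
\int_{B_R\cap\{P>0\}}v^\sigma|\nabla\vartheta|^2\le CR^\sigma\qquad\text{for }R\ge v(0).
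\]
By \eqref{layer}, the integral of $v^{-\sigma}$ over $B_R\cap\{0<v<\delta R\}$ is at most $C\delta^\sigma R^{2-\sigma}$. Hence
\begin{equation}\label{L1}
\int_{B_R\cap\{P>0\}\cap\{v<\delta R\}}|\nabla\vartheta|\le C\delta^{\sigma/2}R\qquad\text{for all }\delta>0 .
\end{equation}
Now take $\chi_p(t)=\min\{1,(t-p)_+/p\}$ in \eqref{ident} and let $p\to0$. We obtain
\begin{equation}\label{meas}
\mathfrak m(\zeta):=\int_{\{P>0\}}d\zeta\wedge d\vartheta=\lim_{p\to0}\frac1p\int_{\{p<P<2p\}}\zeta J .
\end{equation}
So $\mathfrak m$ is a nonnegative measure. Since $v\le CR$ in $B_{2R}$, \eqref{L1} shows that its total mass is finite.

\emph{Step 2: blow-down.} Suppose that $P>0$ somewhere. Then $J$ does not vanish almost everywhere in $\{P>0\}$. Otherwise $P$ would be a positive constant in the whole plane. This is impossible, because $v\to0$ along an ascending curve followed backwards. So $\int\chi_p'(P)J>0$ for some $p$, and \eqref{ident} gives $c_1>0$ such that
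\[
\int_{B_R\cap\{P>0\}}|\nabla\vartheta|\ge c_1R\qquad\text{for large }R .
\]
By \eqref{L1}, there are $c_2>0$ and points of $B_R$ at which $P>0$, $v\ge c_2R$ and $|\nabla\vartheta|\ge c_2/R$. Let $\bar u$ be a limit of $u_R=R^{-\alpha}u(R\,\cdot)$ as $R\to\infty$. Then $\bar u(0)=0$, and there is a point where $\bar P\ge0$ and $\nabla\bar\vartheta\ne0$. By openness, $\bar P>0$ somewhere in a component $G_1$ of $\{\bar u>0\}$.

We claim that $\bar P>0$ in all of $G_1$. Otherwise let $Y\in G_1\cap\partial\{\bar P>0\}$. The map $(\bar\vartheta,\bar P)$ is nonconstant near $Y$, so its local degree at $Y$ is positive. Take a small disc $B$ centered at $Y$ with $0\notin\overline{2B}$. By uniform convergence, for large $R$ the image of $B$ under $(\vartheta_R,P_R)$ covers a fixed square centered at $(\bar\vartheta(Y),0)$. The area formula and \eqref{meas} then bound $\mathfrak m(\{RX:X\in2B\})$ from below, independently of $R$. This contradicts the finiteness of $\mathfrak m$.

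\emph{Step 3: conclusion.} In $G_1$ we have $|\nabla\bar v|\ge\kappa_0$. The ascending curves identify $G_1$ with $\Gamma\times(0,\infty)$, where $\Gamma=G_1\cap\{\bar v=1\}$ is a connected curve.

Suppose that $\Gamma$ is closed. Then $\nabla\bar u$, being normal to $\Gamma$, has winding number $1$ along it. Let $\zeta\ge0$ equal $1$ inside $\Gamma$ and vanish outside a thin outer collar. By Stokes' theorem $\bar{\mathfrak m}(\zeta)=-2\pi$, contradicting Step 1 for $\bar u$.

Hence $G_1$ is simply connected. Theorem \ref{osc}, with $R\to\infty$, shows that $\bar\vartheta$ is constant in $G_1$. Then $\bar P$ is constant too, and it must be zero because $|\bar P|\le C\bar v^s$. This contradiction proves that $P\le0$.

If $P=0$ at a point, the map $(\vartheta,P)$ is not open there, so it is locally constant. Hence $P=0$ and $\nu$ is constant on the whole component. There $U_\nu^{-1}(u)-X\cdot\nu$ is constant, which gives the last assertion.
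\end{proof}

Rescaling by $v(X)$ and using compactness, we obtain a local version.

\begin{corollary}\label{localmodica}
For each $\omega>0$ there is $\delta>0$ such that, if $u$ is a solution in $B_r(X)$ and $0<v(X)\le\delta r$, then $P(X)\le\omega v(X)^s$.
\end{corollary}

We shall use these estimates through the Lipschitz function
\[
\varphi=U^{-1}(u)-X_2 .
\]
In $G$ we have $\nabla\varphi+e_2=\nabla u/\sqrt{2W(u,e_2)}$. By \eqref{W}, the bound $P\le\omega v^s$ gives $|\nabla\varphi+e_2|\le1+C|\nu-e_2|+C\omega$. If $\partial_2\varphi>0$, then $|\nu-e_2|\le\sqrt2\,|\partial_1\varphi|$. Therefore
\begin{equation}\label{HJ}
\partial_2\varphi\le C_0|\partial_1\varphi|+C\omega ,
\end{equation}
with $\omega=0$ for entire solutions. The equality case of Theorem \ref{modica} shows that, for entire solutions,
\begin{equation}\label{rigid}
\varphi=|\nabla\varphi|=0\text{ at a point of }\{X_2>0\}\quad\Longrightarrow\quad u=U(X_2)\text{ in }\{X_2\ge0\}.
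\end{equation}

The next lemma is of Hopf type. Its barrier is in the spirit of \cite{DS}.

\begin{lemma}\label{hopf}
Let $u$ be an entire solution that vanishes on a segment of $\{X_2=0\}$ centered at $0$. If $0$ is in the closure of $G\cap\{X_2>0\}$, then $u=U(X_2)$ in $\{X_2\ge0\}$.
\end{lemma}

\begin{proof}
After rescaling, $u$ vanishes on $[-2a,2a]\times\{0\}$, with $a=2+C_0$. Consider
\[
\varphi-\eta X_2-k(|X_1|+C_0X_2-a)_+^2
\]
on the triangle $\{X_2\ge0,\ |X_1|+C_0X_2\le2a\}$. For large $k$ it is nonpositive on the boundary, and by \eqref{HJ} it has no positive interior maximum. Letting $\eta\to0$, we get $u\le U(X_2)$ in $[-2,2]\times[0,1]$. If the conclusion fails, then by \eqref{rigid} this inequality is strict for $X_2>0$, after a slight further rescaling.

Let $Q=[-2,2]\times[0,2/A]$ and $\Xi=X_2-\eta(1+AX_2-X_1^2)$, with $\eta A\le1$. For $0\le t\le1$, the function $b=U_m(\Xi+t)$ satisfies in $Q$
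\[
F(D^2b)\le\beta(b)-\lambda\eta A\,U_m''+C\eta(U_m''+|U_m'|).
\]
On bounded intervals $|U_m'|\le CU_m''$, uniformly for $m\le1$. So $b$ is a strict supersolution for a universal $A\ge2$.

Set $w_t=U_m((\Xi+t)_+)$. On the lateral sides of $Q$ we have $\Xi\ge X_2+\eta$. On the top side, $u<U(\Xi)$ if $\eta$ is small. On the bottom side $u=0$. So, for small $m$, we have $w_t>u$ on $\partial Q$ for every $t\in[0,1]$, and $w_1>u$ in $Q$. Now decrease $t$. A first contact cannot occur where $\Xi+t<0$, since $w_t$ is a positive constant there. It cannot occur where $\Xi+t\ge0$, since $b\ge w_t$ would then touch $u$ from above. Hence $u\le w_0$. Letting $m\to0$, we find that $u=0$ in $Q\cap\{\Xi\le0\}$. This set is a neighborhood of $0$ in the closed upper half-plane, a contradiction.
\end{proof}

\section{Convexity of blow-ups of the zero set}\label{S:convex}

We return to minimal solutions. A limit of rescalings may vanish at points that are not limits of zeros, so we keep track of the zero sets separately.

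\begin{definition}
A \emph{limit configuration} is a pair $(\bar u,K^*)$ obtained as follows. The functions $u_k$ are rescaled minimal solutions, possibly for different operators, domains and data. They are solutions in $B_{R_k}$, with $R_k\to\infty$ and $u_k(0)=0$. Their zero sets are $K_k$, the set $K^*$ is closed, and
\[
u_k\to\bar u,\qquad\dist(\cdot,K_k)\to\dist(\cdot,K^*)\qquad\text{locally uniformly.}
\]
\end{definition}

Clearly $\bar u=0$ on $K^*$. By a diagonal argument, blow-downs of limit configurations are limit configurations. We first show that a minimal solution cannot be positive and small along a segment. The reason is the following linear fact.

\begin{lemma}\label{valley}
Given $c_0>0$, there is $\delta_0>0$ such that no continuous $\psi>0$ in $B_1$ has both of the following properties.
\begin{enumerate}
\item[(i)] $\Pm(D^2\psi)\le0$ in $B_1$.
\item[(ii)] For each $X\in S=[-\frac12,\frac12]\times\{0\}$ there are $t\in(0,\delta_0]$ and a disc $B'\subset B_t(X)$, of radius $c_0t$, in which $\Pm(D^2\psi)\le-c_0t^{-2}\psi$.
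\end{enumerate}
\end{lemma}

\begin{proof}
Let $m(r)$ be the minimum of $\psi$ on $S\cap\overline{B_r}$. Let $X\in S\cap\overline{B_r}$, where $r+A\delta_0\le\frac12$, and put $m=m(r+A\delta_0)$. Then $\psi\ge m$ on $S\cap B_{At}(X)$. Apply Lemma \ref{arc} to $\psi-\inf\psi$ on successively smaller discs centered at $X$. Each step reduces $(m-\inf\psi)_+$ by a fixed factor. So, given $\eta\in(0,\frac12)$, we can choose $A=A(\eta)$ such that $\psi\ge(1-\eta)m$ in $B_{2t}(X)$.

By (ii) and comparison with a paraboloid, $\psi-(1-\eta)m\ge cm$ in $\frac12B'$. The weak Harnack inequality gives $\psi(X)-(1-\eta)m\ge c_1m$, with $c_1\in(0,1)$ independent of $\eta$. Taking $\eta=c_1/2$, we conclude that
\[
m(r)\ge(1+c_1/2)\,m(r+A\delta_0).
\]
Thus $m(\frac14)/m(\frac12)\to\infty$ as $\delta_0\to0$. On the other hand, Lemma \ref{arc} gives $\psi\ge c\,m(\frac14)$ in $B_{1/20}$, and the weak Harnack inequality then gives $m(\frac12)\ge c\,m(\frac14)$. This is a contradiction for small $\delta_0$.
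\end{proof}

\begin{corollary}\label{segments}
In a limit configuration, every segment on which $\bar u$ vanishes is contained in $K^*$.
\end{corollary}

\begin{proof}
Otherwise the $u_k$ are positive in a fixed closed disc and tend to zero on one of its diameters. Note that $\beta'(u_k)=-\gamma(1-\gamma)v_k^{-2}$. So the function given by Proposition \ref{minimal}(b) contradicts Lemma \ref{valley}, with $t=v_k(X)$ and $B'=B_{t/(2L)}(X)$.
\end{proof}

The main step is to show that two nearby zeros cannot be separated by a gap. We shall surround the gap by a curve on which $u\le U(|X_2|)$, and then apply Proposition \ref{minimal}(a).

\begin{proposition}\label{gap}
For each $\eta>0$ there is $R$ with the following property. A rescaled minimal solution that is a solution in $B_R$ and vanishes at $\pm e_1$ has a zero in the rhombus $\{|X_2|<\eta(1-|X_1|)\}$.
\end{proposition}

\begin{proof}
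Suppose that $u_k$ are counterexamples in $B_{R_k}$, with $R_k\to\infty$, and let $u_k\to\bar u$. Define $\varphi_k$ and $\bar\varphi$ as in Section \ref{S:grad}, each with the profile of its own operator. Let $C_1=C_0+1$ and
\[
H(p)=p_2-C_1|p_1| .
\]
Thus $H(\nabla\varphi_k)$ is the smaller of the derivatives of $\varphi_k$ along $(C_1,1)$ and $(-C_1,1)$. By Corollary \ref{localmodica} and \eqref{HJ}, there are $T_k\to\infty$ and $\omega_k>0$, with $\omega_kT_k\to0$, such that
\begin{equation}\label{Hk}
H(\nabla\varphi_k)\le\omega_k-|\partial_1\varphi_k|\qquad\text{in }\{u_k>0\}\cap B_{4C_1T_k}.
\end{equation}

\emph{Step 1: strict decrease near the two zeros.} We claim that there is $\tau\in(0,1)$ such that, for large $k$,
\begin{equation}\label{strict}
H(\nabla\varphi_k)<-\tau\quad\text{whenever}\quad0<X_2\le\tau,\quad|X_1\mp1|\le C_1X_2,\quad|\varphi_k|\le\tau X_2 .
\end{equation}
Otherwise there are points violating \eqref{strict}, with $\tau\to0$ and $k\to\infty$. By \eqref{Hk} and the inequality $H(p)\le p_2$, we have $\nabla\varphi_k\to0$ at these points. Rescale about $\pm e_1$ so that the points have height $1$. By \eqref{rigid}, the limit is a half-plane solution in $\{X_2\ge0\}$, so it vanishes on the horizontal axis. But the rescaled functions are positive in a fixed sector around half of that axis, on any bounded set and for large $k$. This contradicts Corollary \ref{segments}.

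\emph{Step 2: lateral curves.} For small $\varrho>0$, let $\ell$ be continuous and piecewise linear with $\ell(0)=\omega_k\varrho$. Its slope is $-\tau$ on $[\varrho,\tau]$ and $2\omega_k$ elsewhere. We claim that there is a $C_1$-Lipschitz function $g$ on $[0,T_k]$ with
\[
g(0)=\pm1,\qquad\varphi_k(g(t),t)\le\ell(t).
\]
By the Arzel\`a--Ascoli theorem, there is a largest interval $[0,t]$ on which such a $g$ exists. Suppose that $t<T_k$. If $\varphi_k<\ell$ at the endpoint, $g$ can be continued. If $\varphi_k=\ell$ there, then $u_k>0$, because $t+\ell(t)>0$. Moreover $H(\nabla\varphi_k)<\ell'(t+)$, by \eqref{strict} if $\varrho\le t<\tau$ and by \eqref{Hk} otherwise. So $g$ can be continued with slope $C_1$ or $-C_1$. This proves the claim.

Let $\varrho\to0$. For large $k$ we obtain $C_1$-Lipschitz functions $g_k^\pm$, with $g_k^\pm(0)=\pm1$, such that
\begin{equation}\label{curves}
\varphi_k(g_k^\pm(t),t)\le-\frac\tau2\min\{t,\tau\}\qquad\text{for }0\le t\le T_k .
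\end{equation}
Replacing them by their minimum and maximum, we may assume that $g_k^-\le g_k^+$. Let $g^\pm$ be their limits, and let $I_t=[g^-(t),g^+(t)]\times\{t\}$.

\emph{Step 3: closing the curves.} We claim that $\bar\varphi<0$ on $I_T$ for some $T\ge1$. Otherwise the Lipschitz function $m(t)=\max_{I_t}\bar\varphi$ is nonnegative for $t\ge1$. By \eqref{curves}, the maximum is attained at an interior point $Y_t$ of $I_t$. There $\bar u>0$ and $\partial_1\bar\varphi=0$, so $\partial_2\bar\varphi\le0$ by \eqref{HJ}. At points where $m$ is differentiable,
\[
m'(t)=\partial_2\bar\varphi(Y_t)=-|\nabla\bar\varphi(Y_t)| .
\]
Hence $m$ is bounded and $|\nabla\bar\varphi(Y_t)|$ is integrable on $[1,\infty)$. In particular,
\[
t\,|\nabla\bar\varphi(Y_t)|\to0\qquad\text{along a sequence }t\to\infty .
\]
By \eqref{rigid}, the rescalings of $\bar u$ by these factors $t$ converge to a half-plane solution in $\{X_2>0\}$. So in the $t/2$-neighborhood of $I_t$ we have $|\nabla\bar v|\ge\kappa_0/2$, and $\bar v$ is comparable to $t$. At $Y_t$ we have $\bar\nu=e_2$ and $|\bar P|\le Ct^s|\nabla\bar\varphi(Y_t)|$. Since $\bar P\le0$, the Harnack inequality extends this bound to the $t/4$-neighborhood of $I_t$. By \eqref{local},
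\[
|\partial_1\bar\varphi|\le C|\bar\nu-e_2|\le C|\nabla\bar\varphi(Y_t)|\qquad\text{on }I_t .
\]
The length of $I_t$ is at most $Ct$, so $\osc_{I_t}\bar\varphi\to0$. But \eqref{curves} gives $\osc_{I_t}\bar\varphi\ge\tau^2/2$. This proves the claim.

\emph{Step 4: conclusion.} For large $k$ we have $\varphi_k\le0$ on the curves $g_k^\pm$ up to height $T$, and on the horizontal segment joining them at that height. The same construction applies in the lower half-plane, by the change $X\mapsto-X$. Together, these curves bound an open set $D$ containing $0$, with $u_k\le U(|X_2|)$ on $\partial D$. Proposition \ref{minimal}(a) gives $u_k(0)=0$, a contradiction.
\end{proof}

\begin{theorem}[Classification of limits]\label{class}
For every limit configuration $(\bar u,K^*)$, the set $K^*$ is convex. If it is unbounded and is not the whole plane, then it is a line, a strip or a half-plane, and $\bar u$ is a half-plane solution on each component of its complement.
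\end{theorem}

\begin{proof}
Suppose that $K^*$ is not convex. By Motzkin's theorem, some point $Y$ has two distinct nearest points $Z^\pm$ in $K^*$. Let $Z_k^\pm$ be points of $K_k$ nearest to $Y^\pm=(Y+Z^\pm)/2$. Then $Z_k^\pm\to Z^\pm$. For large $k$, the set $K_k$ misses the discs centered at $Y^\pm$ with $Z_k^\pm$ on their boundaries. It also misses any given compact subset of the disc centered at $Y$ with $Z^\pm$ on its boundary. Since $(Z^\mp-Z^\pm)\cdot(Y-Z^\pm)>0$, it follows that $K_k$ misses an open rhombus of fixed aperture with diagonal $[Z_k^-,Z_k^+]$. This contradicts Proposition \ref{gap}.

Suppose next that $\partial K^*$ contains a segment. By Corollary \ref{segments}, the set $\{\bar u=0\}\setminus K^*$ has empty interior. So Lemma \ref{hopf} applies on a side of the segment opposite to $K^*$, and $\bar u$ is a half-plane solution there. By Corollary \ref{segments} again, $K^*$ contains the whole line through the segment. A closed convex set other than $\R^2$ that contains a line is a line, a strip or a half-plane. The same argument then applies to each component of the complement.

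Finally, let $K^*\ne\R^2$ be unbounded. Its blow-down is its recession cone, which is neither $\{0\}$ nor $\R^2$. The boundary of this cone contains a segment, so by the previous paragraph the cone contains a line. Then $K^*$ contains a line as well, and the previous paragraph applies to $K^*$.
\end{proof}

\section{Regularity of the free boundary}\label{S:reg}

We can now prove the main result. Convexity of blow-ups separates the components of $K$ and removes the critical points near them, so that Theorem \ref{osc} applies. It then remains to show that two sheets of the free boundary cannot touch.

\begin{theorem}[Structure of the free boundary]\label{main}
Let $\Omega\subset\R^2$ be a bounded $C^2$ domain, let $f>0$ be continuous on $\partial\Omega$, and let $0<\gamma<1$. Let $F$ be uniformly elliptic with $F(0)=0$, and let $u$ be the minimal solution of \eqref{problem}. Assume that $K=\{u=0\}$ is nonempty, and put $\rho_0=\dist(K,\partial\Omega)>0$. There are $c,C,\mu>0$, depending only on $\gamma,\lambda,\Lambda$, such that the following hold.
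\begin{enumerate}
\item[(a)] Distinct components of $K$ are at distance at least $c\rho_0$. In particular, there are finitely many of them.
\item[(b)] Each component is either a point or the closure of a domain bounded by finitely many disjoint $C^{1,\mu}$ Jordan curves.
\item[(c)] $\mathcal H^1(\mathfrak F\cap B_r(Z))\le Cr$ for all $Z\in\mathfrak F$ and $r\le c\rho_0$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: separation.} By Theorem \ref{class} and compactness, there is a universal $c$ with the following property. If $Z,Z'\in K$ and $|Z-Z'|\le c\rho_0$, then $K$ has a point within $|Z-Z'|/10$ of their midpoint. That point is within $\frac35|Z-Z'|$ of both $Z$ and $Z'$. Repeating the construction dyadically produces a continuous path in $K$ from $Z$ to $Z'$. This proves (a).

\emph{Step 2: no critical points.} Let $K_0$ be a component with more than one point, and put $d_0=\min\{\diam K_0,\rho_0\}$. We claim that, for $R=cd_0$ with $c$ universal,
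\begin{equation}\label{nocrit}
|\nabla v|\ge\kappa_0/2\qquad\text{whenever }0<\dist(X,K_0)\le2R .
\end{equation}
Otherwise take a sequence of counterexamples $X$ with $\dist(X,K_0)/d_0\to0$. By (a), the zeros nearest to $X$ belong to $K_0$. Rescale about such a zero by the factor $\dist(X,K_0)$. Since $K_0$ is connected, the limit $K^*$ is unbounded, and the points $X$ converge to a point at distance $1$ from it. By Theorem \ref{class}, $\bar u>0$ and $\bar P=0$ at that point. So $|\nabla\bar v|\ge\kappa_0$ there, a contradiction.

Let $\dist(X,K_0)\le R$. For small $c$, the disc $B_R(X)$ meets no other component of $K$ and does not contain $K_0$. So a Jordan curve in $G\cap B_R(X)$ encloses no zero of $u$. Hence the components of $G\cap B_R(X)$ are simply connected. By \eqref{nocrit}, Theorem \ref{osc} applies to each of them.

\emph{Step 3: graphs.} Fix $Z\in\partial K_0$. Let $r=c_1R$ and $Y\in G\cap B_{c_2r}(Z)$, with $c_1$ and $c_2$ small and universal. Choose coordinates with $Y=0$ and $\nu(Y)=e_2$. By Theorem \ref{osc}, in the component $E$ of $G\cap B_{4r}$ containing $0$ we have
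\[
\partial_2v\ge\kappa_0/4,\qquad|\partial_1v|\le\partial_2v/50 .
\]
Moving down from $0$, we therefore reach $K$ within distance $4v(0)/\kappa_0\le r/100$. For $0<t\le v(0)$, the level curve $\{v=t\}$ that crosses this vertical segment continues in $E$ as a graph $X_2=g_t(X_1)$ over $|X_1|\le2r$, with $|g_t'|\le1/50$. Theorem \ref{osc}, applied at points of this graph, gives
\[
|g_t'(a)-g_t'(b)|\le C(|a-b|/R)^\mu\qquad\text{for }|a-b|\ge t .
\]
As $t\downarrow0$, the functions $g_t$ decrease to a function $g\in C^{1,\mu}$ that satisfies the same bounds. Its graph lies in $K$, and the region $\{|X_1|<2r,\ g(X_1)<X_2<2r\}$ lies in $E$.

Thus each component of $G\cap B_r(Z)$ that meets $B_{c_2r}(Z)$ is the part of $B_r(Z)$ above a nearly flat $C^{1,\mu}$ graph passing close to $Z$. Such a component has more than a third of the area of the disc, so there are at most two of them. Hence $\mathfrak F\cap B_{c_2r}(Z)$ is contained in at most two graphs. Together with (a) and a covering argument, this proves (c). If $Z$ lies on only one of the graphs, then near $Z$ the set $G$ is exactly the region above it. So (b) follows once we show that $Z$ cannot lie on both.

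\emph{Step 4: the graphs do not touch.} Suppose that $Z=0$ lies on both graphs. The two regions are disjoint, so the graphs are tangent at $0$, say to $\{X_2=0\}$, with opposite normals. Rescale both $u$ and $u_\eps$ by the factor $u_\eps(0)^{1/\alpha}$, which tends to $0$. By Theorem \ref{class}, the rescalings of $u$ converge to $U(|X_2|)$, where $U$ is the profile of the limiting operator $\bar F$. By Proposition \ref{basic}, the rescalings of $u_\eps$ converge to a function $w$ such that $w^{1/\alpha}$ is Lipschitz and
\[
w\ge U(|X_2|),\qquad w(0)=1,\qquad0\le\bar F(D^2w)\le\beta(w)\ \text{ in }\{w>0\}.
\]
In particular $w\in C^1(\R^2)$. Off the horizontal axis, $\psi=w-U(|X_2|)\ge0$ satisfies
\begin{equation}\label{double}
\Pm(D^2\psi)\le\beta(U+\psi)-\beta(U)\le0 .
\end{equation}
Since $\psi$ is $C^1$, no test function touches $\psi-\eta|X_2|$ from below on the axis. Letting $\eta\to0$, we see that $\Pm(D^2\psi)\le0$ in $\R^2$. As $\psi(0)=1$, we have $\psi>0$.

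The functions $\psi_T=T^{-\alpha}\psi(T\,\cdot)$ are uniformly Lipschitz on bounded sets for $T\ge1$, and $\psi_T(0)\to0$ as $T\to\infty$. By the weak Harnack inequality, they tend to zero uniformly in $B_1$. Given a small $t$, choose $T$ so that $\psi_T\le t^\alpha$ in $B_1$. For $X$ on the horizontal axis, the rescaled profile is comparable to $t^\alpha$ in $B_{t/4}(X+\frac t2e_2)$. So \eqref{double} gives $\Pm(D^2\psi_T)\le-c_0t^{-2}\psi_T$ in that disc, with $c_0$ universal. For $t=\delta_0$ this contradicts Lemma \ref{valley}, and the proof is complete.
\end{proof}

\section{Isolated free boundary points}\label{S:iso}

We end with the exceptional points in Theorem \ref{main}. We show that they occur, and give two conditions under which they do not. For the Laplacian, radial minimizers appear only from dimension three on; see \cite{SY}. Our example uses an operator that acts on the radial cone as the Laplacian does in a high dimension.

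\begin{theorem}[Existence of isolated zeros]
Let $0<\gamma<1$ and $F(M)=\Theta\,e_{\max}(M)+e_{\min}(M)$, where $e_{\max}$ and $e_{\min}$ are the eigenvalues of $M$. Define $c_*$ by $c_*^{2-\gamma}=\gamma/(\alpha(\Theta+\alpha-1))$. If $\Theta$ is large, the minimal solution in $B_1$ with $f\equiv c_*$ is $c_*|X|^\alpha$.
\end{theorem}

\begin{proof}
For a radial function $c_*V(r)^\alpha$, put $p=VV'/r$ and $q=VV''+(\alpha-1)V'^2$. The equation reads
\[
\max\{\Theta p+q,\ p+\Theta q\}=\Theta+\alpha-1 .
\]

First let $k=4-\alpha\in(2,3)$ and $V=(r^k+t)^{1/k}$, with $t>0$. In terms of $y=r/V\in[0,1)$,
\[
p=y^{k-2},\qquad q=(k-1)y^{k-2}-2(k-2)y^{2k-2}.
\]
The maximum of $q$ is attained at $y^k=1/4$ and equals $q_0=\frac k2\,4^{-(k-2)/k}$. We have $q_0<1$, because $k\log(k/2)-(k-2)\log4$ is convex, vanishes at $2$ and is negative at $3$. So $p+\Theta q\le1+\Theta q_0<\Theta$ for large $\Theta$. Also $\Theta p+q$ is increasing in $y$ when $\Theta\ge6$, and it equals $\Theta+\alpha-1$ at $y=1$. Thus $c_*V^\alpha$ is a positive supersolution. By \eqref{inf}, letting $t\to0$, we get $u\le c_*|X|^\alpha$.

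Next let $A=\Theta/2$ and $V=(r-tr^{-A})_+$, with $0<t\le1$. Where $V>0$, in terms of $y=tr^{-A-1}\in(0,1)$,
\begin{multline*}
\Theta p+q-(\Theta+\alpha-1)\\
=y\big[\Theta(A-1-Ay)+(\alpha-1)A(2+Ay)-A(A+1)(1-y)\big].
\end{multline*}
The bracket is affine in $y$, and for large $\Theta$ it is positive at $y=0$ and at $y=1$. So $c_*V^\alpha$ is a strict subsolution where positive. It is smaller than $c_*$ on $\partial B_1$, and it vanishes in $B_1$ when $t=1$. Decreasing $t$ to $0$ shows that every competitor in \eqref{inf} lies above $c_*|X|^\alpha$.
\end{proof}

\begin{theorem}[Full regularity for small ellipticity ratio]
If \eqref{ratio} holds, the minimal solution has no isolated zeros. Thus $\mathfrak F$ is a finite union of disjoint $C^{1,\mu}$ Jordan curves.
\end{theorem}

\begin{proof}
Put $\Theta=\Lambda/\lambda$ and $k_0=\frac12\gamma(1-\gamma)\alpha^2$. Condition \eqref{ratio} says that $(\Theta-1)^2<4k_0$. Fix $k<k_0$ with $(\Theta-1)^2<4k$. Let $b$ be the radial solution of
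\[
\Pm(D^2b)=-\lambda k|X|^{-2}b,\qquad b(1)=1,\quad b'(1)=0 .
\]
For $r\ge1$, the quantity $y=-rb'/b$ satisfies
\[
ry'=\min\{y^2-(\Theta-1)y+k,\ y^2+k/\Theta\}\ge c(1+y^2).
\]
So $b$ decreases and vanishes at some finite radius $A$.

Suppose that $0$ is an isolated zero. By Corollary \ref{localmodica} and \eqref{W}, we have $v^2\le(2/(\lambda\alpha^2)+o(1))|X|^2$ as $X\to0$. Hence $-\beta'(u)\ge(\lambda k_0-o(1))|X|^{-2}$. Rescale so that a small disc becomes $B_A$, and then take $\eps$ small. By \eqref{psi}, the positive function $\psi=u_\eps-u$ satisfies
\[
\Pm(D^2\psi)<-\lambda k|X|^{-2}\psi\qquad\text{for }1\le|X|\le A .
\]
As $\psi$ is $C^1$, it also satisfies $\Pm(D^2\psi)\le0$ across the origin. Extend $b$ by $1$ in $B_1$. By the minimum principle, the minimum $m>0$ of $\psi/b$ over $B_A$ is attained at a point with $1\le|X|<A$. The solution of the differential equation for $b$ is at most $1$ just inside $\partial B_1$. So $m$ times this solution touches $\psi$ from below at that point, contradicting the strict inequality.
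\end{proof}

We do not claim that the constant in \eqref{ratio} is optimal. For an arbitrary operator, the isolated zeros disappear under a small change of the datum.

\begin{theorem}[Generic full regularity]
Let $F$ be uniformly elliptic, and let $u_t$ be the minimal solution with datum $f+t$. For all but finitely many $t\ge0$, the free boundary of $u_t$ is empty or is a finite union of disjoint $C^{1,\mu}$ Jordan curves.
\end{theorem}

\begin{proof}
Let $K_t=\{u_t=0\}$. These sets decrease with $t$, so they stay at a fixed distance $\rho_0>0$ from $\partial\Omega$. Let $t<t'$. If $\delta$ and then $|Y|$ are small, we have $u_t<u_{t'}(\cdot+Y)$ on $\{d=\delta\}$. Applying \eqref{CP} to translates of the approximations of $u_{t'}$, we get $u_t\le u_{t'}(\cdot+Y)$ in $\{d>\delta\}$. Hence $K_{t'}$ lies in the interior of $K_t$.

Now let $Z$ be isolated in $K_t$ and $Z'$ be isolated in $K_{t'}$. Then $Z'$ is an interior point of $K_t$, so it belongs to a component of $K_t$ other than $\{Z\}$. By Theorem \ref{main}(a), $|Z-Z'|\ge c\rho_0$. Since $\Omega$ is bounded, isolated zeros occur for only finitely many values of $t$.
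\end{proof}

\end{document}
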